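\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\kb}{\bar{k}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title{$R$-equivalence on twisted moduli spaces of vector bundles
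and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stable Azumaya algebra of coprime type on a curve over a field $k$
of characteristic zero defines a Fano variety $M$, which is a $k$-form
of the moduli space of stable bundles of rank $r$ with fixed
determinant. We show that the set $M(k)/R$ of $R$-equivalence classes
is an explicit group of functions modulo reduced norms, and that it
injects into $\CH_0(M)$. Hence $M$ is retract rational if and only if
it is universally $\CH_0$-trivial. If $k$ is a number field and $r$ is
squarefree, then $M(k)/R$ is finite and equals the product of the sets
$M(k_v)/R$. In particular $R$-equivalence is finite on every smooth
intersection of two quadrics in $\PP^5$ over a number field.
\end{abstract}

\section{Introduction}

Following Manin, two rational points of a projective variety $X$ over
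a field $k$ are called $R$-equivalent if they are joined by a chain of
rational curves defined over $k$. For $X$ smooth and rationally
connected, Koll\'ar \cite{ko} proved that $X(k)/R$ is finite when $k$
is a local field. Over a number field finiteness is an open problem
(see \cite{ct}). It is known for compactifications of tori \cite{cs}
and of reductive groups \cite{gi}, for conic bundles with few singular
fibres \cite{cc}, and for smooth intersections of two quadrics in
$\PP^n$ with $n \geq 7$ \cite{css}. For two quadrics in $\PP^5$,
Colliot-Th\'el\`ene and Skorobogatov proved weak approximation in the
presence of a rational point \cite{csk1}, and the finiteness of the
Chow group of zero-cycles of degree zero (\cite{csk2}, see also
\cite{ps}). As far as I know, it has remained open for these
threefolds whether $X(k)/R$ is finite, and whether it injects into
$\CH_0(X)$.

\bigskip

Over an algebraic closure, such a threefold is the smallest of the
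moduli spaces $\SU_C(r,L)$ of stable bundles of rank $r$ and
determinant $L$ on a curve of genus $g \geq 2$, with $r$ and $\deg L$
coprime. Here we determine $R$-equivalence on twisted forms of these
spaces in every rank and genus, over any field of characteristic zero.
The forms in question, $M = M_\cA$, are attached to Azumaya algebras
$\cA$ on $C$. They include every twist of $\SU_C(r,L)$ by a torsor
under $JC[r]$ which has a rational point, and they occur in work on
the period-index problem \cite{li}, \cite{ip}. We show (Theorem
\ref{main}) that the reduced norm of a rational section gives a
bijection
$$ M(k)/R \ \cong \ S(\cA) = K^*_\cA \,/\, k^* \Nrd(A^*). $$
Here $A$ is the generic fibre of $\cA$, and $K^*_\cA$ is the group of
functions on $C$ whose order at each closed point is divisible by the
index of $\cA$ at that point. We also show that two points with the
same class in $\CH_0(M)$ lie on a single rational curve.

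\bigskip

The main step (Proposition \ref{moving}) says that two bundles with
the same invariant have, after twisting, sections which degenerate
along the same reduced divisor $Z$. Both bundles are then Hecke
modifications of $\cA$ along $Z$, and these modifications are
parametrized by a Weil restriction of a projective space.

\bigskip

As a first application we obtain a criterion for retract rationality
(Theorem \ref{retract}). The varieties $M$ are geometrically rational
\cite{ks} and always unirational over $k$, but we give examples in
each rank and genus which are not retract rational. Over a number
field we prove weak approximation for all $r$ and, for squarefree $r$,
that $M(k)/R \to \prod_v M(k_v)/R$ is a bijection of finite sets
(Theorem \ref{global}). The case $g=r=2$ answers the two questions on
intersections of quadrics (Corollary \ref{quadrics}). I do not prove
finiteness when $r$ has a square factor, and I do not decide when $M$
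is stably rational.

\bigskip

Several ingredients come from earlier work. Hecke modifications are
used as in \cite{nr2}. For $r=2$, groups of the type $S(\cA)$ appear
in the computation of zero-cycles on quadric surface bundles in
\cite{csk2}, and the related question of universal $\CH_0$-triviality
is studied in \cite{cp2}. Classifying ideals of an order by their
reduced norms is Eichler's idea (see \cite{re}). Our proof of weak
approximation is a simple instance of Salberger's method of
approximating effective zero-cycles \cite{sa}.

\section{Twisted moduli spaces}

Throughout, $k$ is a field of characteristic zero, and a bar denotes
base change to an algebraic closure $\kb$. Let $C$ be a smooth
projective geometrically connected curve of genus $g \geq 2$ over $k$,
with function field $K$ and canonical bundle $\omega$. Let $\cA$ be an
Azumaya algebra of degree $r \geq 2$ on $C$, with generic fibre $A$.

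\subsection{Line bundles over an Azumaya algebra}

An \emph{$\cA$-line bundle} is a right $\cA$-module $E$ which is
locally free of rank $r^2$ over $\cO_C$. Families are defined in the
same way. Such a module is locally isomorphic to $\cA$. Applying the
reduced norm to its transition functions gives a line bundle $\Nrd E$,
and $\Nrd(E \otimes \xi) = \Nrd E \otimes \xi^r$ for
$\xi \in \Pic(C)$.

An isomorphism $u$ between the generic fibres of $E$ and $E'$ induces
a rational section $\Nrd u$ of $\cHom(\Nrd E, \Nrd E')$. We denote its
divisor by $Z(u)$. It is additive under composition. A rational
section $s$ of $E$ is regarded as a map from $\cA$ to $E$; we call $s$
a \emph{generator} if $\Nrd s \neq 0$.

By Tsen's theorem $\bar\cA = \cEnd(V_0)$ for a vector bundle $V_0$ of
rank $r$ on $\bar C$. The $\bar\cA$-line bundles are the sheaves
$\cHom(V_0,V)$ with $V$ of rank $r$, and
$$ \Nrd \cHom(V_0,V) = \det V \otimes (\det V_0)^{-1}. $$
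We call $E$ \emph{stable} if the corresponding bundle $V$ is stable.
We say that $\cA$ is \emph{of coprime type} if $\deg V_0$ is prime to
$r$. Neither notion depends on the choice of $V_0$.

\begin{lem} \label{bertini}
Let $E$ be an $\cA$-line bundle and let $\Sigma, \Sigma'$ be disjoint
finite sets of closed points of $C$. Let $s_0 \in H^0(C,E)$, and let
$H \subset H^0(C,E)$ be a subspace which generates $E$ as an
$\cO_C$-module outside $\Sigma$. Then there is a generator
$s \in s_0+H$ such that $Z(s)$ is reduced outside $\Sigma$ and
disjoint from $\Sigma'$.
\end{lem}

\begin{proof}
The evaluation map from $(s_0+H) \times (C \setminus \Sigma)$ to the
total space of $E$ is smooth. The hypersurface $\Nrd = 0$ is reduced,
hence so is its inverse image. By generic smoothness $Z(s)$ is reduced
outside $\Sigma$ for general $s$. The other requirements are also
non-empty open conditions on $s$, and $k$ is infinite.
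\end{proof}

\subsection{The moduli space}

Whenever the letter $M$ appears, we assume that \emph{$\cA$ is stable
and of coprime type}. Consider the stack of families of stable
$\cA$-line bundles whose reduced norm is pulled back from the base of
the family. Over $\kb$ it is a $\mathbb{G}_m$-gerbe over
$\SU_{\bar C}(r,\det V_0)$. The latter is a smooth Fano variety with
Picard group $\ZZ$, and it carries a Poincar\'e bundle \cite{ra}. By
Galois descent the stack is a $\mathbb{G}_m$-gerbe over a smooth
projective $k$-variety $M = M_\cA$ with
$\bar M = \SU_{\bar C}(r,\det V_0)$ (see also \cite{li}).

The class of this gerbe in $\Br(M)$ vanishes over $\kb$. Since
$H^1(k,\Pic \bar M) = 0$, it comes from $\Br(k)$. It vanishes at the
rational point defined by $\cA$ itself, so it is zero. Therefore there
is a universal $\cA$-line bundle $\cE$ on $C \times M$. For any field
$F \supset k$, the set $M(F)$ consists of the isomorphism classes of
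stable $\cA_F$-line bundles with trivial reduced norm.

The following lemma identifies the forms which arise in this way.

\begin{lem} \label{recognition}
Let $X$ be a $k$-variety, $x_0 \in X(k)$, and let $\cB$ be an Azumaya
algebra on $C \times X$. Suppose that there is an isomorphism
$\bar X \cong \SU_{\bar C}(r,L)$, with $\deg L$ prime to $r$, under
which $\bar\cB = \cEnd(\cU)$ for a Poincar\'e bundle $\cU$. Then
$X \cong M_\cA$ for $\cA = \cB_{|C \times x_0}$.
\end{lem}

\begin{proof}
The restriction of $[\cB]-[\cA] \in \Br(C \times X)$ to $X_K$ vanishes
over an algebraic closure of $K$, and it vanishes at $x_0$. So it is
zero, by the argument just given. Since $C \times X$ is smooth, we get
$[\cB]=[\cA]$. Thus there is a $(\cB,\cA)$-bimodule $\mathcal{F}$ on
$C \times X$ which is locally free of rank $r^2$. Such bimodules are
unique up to a line bundle. After twisting by a line bundle on $C$, we
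may assume that $\mathcal{F}_{|C \times x_0} = \cA$ as a bimodule.

Then $\bar{\mathcal{F}}$ and $\cHom(\cU_{x_0},\cU)$ differ by a line
bundle which is trivial on $\bar C \times x_0$, and hence comes from
$\bar X$. So $\mathcal{F}$ defines a morphism $X \to M_\cA$, which is
an isomorphism over $\kb$.
\end{proof}

For instance, the action of $JC[r]$ on $\SU_C(r,L)$ lifts canonically
to $\cEnd(\cU)$. So the lemma applies to any twist by a
$JC[r]$-torsor which has a rational point.

\subsection{The norm invariant}

For a closed point $x \in C$, let $v_x$ be its valuation, $\pi$ a
uniformizer and $\kappa(x)$ the residue field. Write
$\cA \otimes \kappa(x) = M_n(\Delta)$, where $\Delta$ is a division
algebra of degree $m_x$. The completions of $\cA$ and $A$ at $x$ are
$$ \hat\cA_x \cong M_n(\Delta[[\pi]]) \qquad \text{and} \qquad
\hat A_x \cong M_n(\Delta((\pi))). $$

\begin{lem} \label{local}
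Let $h,h' \in \hat A_x^*$.
\begin{enumerate}
\item We have $v_x(\Nrd A^*) = v_x(\Nrd \hat A_x^*) = m_x \ZZ$.
\item If $h \in \hat\cA_x$, then the module $\hat\cA_x/h\hat\cA_x$ has
length $v_x(\Nrd h)/m_x$.
\item If $v_x(\Nrd h) = v_x(\Nrd h')$, then
$h'\hat\cA_x = uh\hat\cA_x$ for a product $u$ of commutators in
$\hat A_x^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Up to units of $\hat\cA_x$ on both sides, $h$ equals
$\diag(\pi^{j_1},\ldots,\pi^{j_n})$. The reduced norm of this matrix
has valuation $m_x \sum j_i$. Since $A$ is dense in $\hat A_x$, this
gives (1) and (2).

By row operations over the skew field $\Delta((\pi))$ we can write
$h = e \cdot \diag(\delta,1,\ldots,1)$, where $e$ is a product of
elementary matrices $e_{ij}(\lambda)$. Hence
$$ h\hat\cA_x = e \cdot \diag(\pi^j,1,\ldots,1)\hat\cA_x,
\qquad \text{with} \quad jm_x = v_x(\Nrd h). $$
The same holds for $h'$, with the same $j$. Finally $e_{ij}(\lambda)$
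is the commutator of $\diag(1,\ldots,2,\ldots,1)$, with $2$ in
position $i$, and $e_{ij}(\lambda)$. This proves (3).
\end{proof}

We define
$$ K^*_\cA = \{ f \in K^* \ | \ v_x(f) \in m_x\ZZ \ \text{for all} \ x \},
\qquad S(\cA) = K^*_\cA / k^* \Nrd(A^*). $$
The group $S(\cA)$ is killed by $r$, and it is trivial if $A$ is
split.

Let $E$ be an $\cA$-line bundle, not necessarily stable, with
$\Nrd E \cong \cO_C$. If $s$ is a generator of $E$, then $Z(s)$ is the
divisor of a function $f$, which lies in $K^*_\cA$ by Lemma
\ref{local}(1). Any other generator is $sa$ with $a \in A^*$. So
$$ \nu(E) := [f] \in S(\cA) $$
is well defined. It is compatible with extension of $k$, and
$\nu(\cA)=1$.

\begin{lem} \label{realize}
Every element of $S(\cA)$ equals $\nu(E)$ for some $\cA$-line bundle
$E$ with trivial reduced norm.
\end{lem}

\begin{proof}
Given $f \in K^*_\cA$, choose $h_x \in A^*$ with
$v_x(\Nrd h_x) = -v_x(f)$, taking $h_x=1$ for almost all $x$. Let
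$E \subset A$ be the subsheaf with stalks $h_x\cA_x$. Its generator
$1$ satisfies $Z(1) = \dv f$.
\end{proof}

\subsection{Hecke modifications} \label{hecke}

Let $P \to C$ be the Severi--Brauer scheme of right ideals of $\cA$ of
rank $r$. For $N \geq 1$, let $U_N \subset |\omega^{rN}|$ be the open
set of reduced divisors. Let $Y_N$ be the variety of pairs $(Z,\ell)$,
where $Z \in U_N$ and $\ell$ is a section of $P$ over $Z$. This is a
Weil restriction along the universal divisor, which is finite \'etale
over $U_N$. So $Y_N \to U_N$ is smooth. If the fibre $Y_Z$ over
$Z \in U_N(k)$ has a rational point, then $\cA_{|Z}$ is split and
\begin{equation} \label{fibre}
Y_Z \ \cong \ \prod_{x \in Z} R_{\kappa(x)/k} \, \PP^{r-1}.
\end{equation}

Given $(Z,\ell)$, let $F_\ell \subset \cA(Z)$ be the inverse image of
$\ell \otimes \cO(Z)_{|Z}$, and put
$E_\ell = F_\ell \otimes \omega^{-N}$. Over $\kb$ this is the positive
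elementary transformation of $V_0$ along one line at each point of
$Z$. The inclusion $\cA \subset F_\ell$ has divisor $Z$. Hence
$\Nrd E_\ell$ is trivial, and
\begin{equation} \label{onlyz}
\nu(E_\ell) \ \text{depends only on} \ Z.
\end{equation}
The $E_\ell$ form a family over $Y_N$. On the open set $Y_N^s$ where
they are stable we obtain a classifying morphism
$\phi : Y_N^s \to M$.

Conversely, let $E$ have trivial reduced norm, and let
$s \in H^0(C,E \otimes \omega^N)$ be a generator such that $Z = Z(s)$
is reduced. Over $\kb$, the section $s$ has the form
$\diag(\pi,1,\ldots,1)$ near each point of $Z$. So the kernel
$\ell(s)$ of $s_{|Z} : \cA_{|Z} \to (E \otimes \omega^N)_{|Z}$ is a
point of $Y_Z(k)$, and $s$ induces an isomorphism
\begin{equation} \label{recover}
E_{\ell(s)} \cong E.
\end{equation}

\section{$R$-equivalence}

\subsection{Statement of the main theorem}

\begin{thm} \label{main}
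Let $\cA$ be stable and of coprime type, and let $M = M_\cA$. Then
$\nu$ induces a bijection $M(k)/R \to S(\cA)$. In more detail:
\begin{enumerate}
\item For $E,E' \in M(k)$ the following conditions are equivalent.
\begin{enumerate}
\item Some $k$-morphism $\PP^1 \to M$ sends $0$ to $E$ and $1$ to $E'$.
\item $E$ and $E'$ are $R$-equivalent.
\item $E$ and $E'$ have the same class in $\CH_0(M)$.
\item $\nu(E) = \nu(E')$.
\end{enumerate}
\item For every $\sigma \in S(\cA)$ there are an open subset $W$ of an
affine space over $k$ and a dominant morphism $\psi : W \to M$ with
$\psi(W(k)) \subset \nu^{-1}(\sigma)$. In particular $M$ is
unirational over $k$, and each $R$-equivalence class is Zariski dense.
\end{enumerate}
\end{thm}

The implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) hold on any
projective variety. The next three subsections prove
(c) $\Rightarrow$ (d), (d) $\Rightarrow$ (a), and part (2).

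\subsection{Rational equivalence}

Let $K_0(\cA)$ be the Grothendieck group of coherent right
$\cA$-modules.

\begin{lem} \label{kzero}
Let $E,E'$ be $\cA$-line bundles with trivial reduced norm. If
$[E]=[E']$ in $K_0(\cA)$, then $\nu(E)=\nu(E')$.
\end{lem}

\begin{proof}
We identify the Grothendieck group of torsion $\cA$-modules with the
group of divisors $\bigoplus_x m_x\ZZ \cdot x$, by sending the simple
module at $x$ to $m_x \cdot x$. By Lemma \ref{local}(2), the cokernel
of an injective map $u$ of $\cA$-line bundles has class $Z(u)$. The
localization sequence (\cite{qu} \S 5) reads
$$ K_1(A) \stackrel{\partial}{\lra} \bigoplus_x m_x\ZZ \cdot x
\stackrel{i}{\lra} K_0(\cA). $$
The group $K_1(A)$ is a quotient of $A^*$, and
$\partial(a) = \pm \dv \Nrd a$.

Let $s,s'$ be generators of $E,E'$. Comparing $\cA$ and $E$ with a
submodule of $\cA$ of finite colength on which $s$ is regular, we find
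$[E]-[\cA] = i(Z(s))$, and likewise for $E'$. So $[E]=[E']$ implies
that $Z(s)-Z(s') = \dv \Nrd a$ for some $a \in A^*$. This means that
$\nu(E)=\nu(E')$.
\end{proof}

Let $p$ and $q$ be the projections of $C \times M$ to $C$ and $M$.
Sending a closed point to its structure sheaf gives a homomorphism
$\CH_0(M) \to K_0(M)$. We compose it with
$$ K_0(M) \lra K_0(\cA), \qquad
[\mathcal{G}] \longmapsto [Rp_*(q^*\mathcal{G} \otimes \cE)]. $$
The composite sends a point $E \in M(k)$ to $[E]$. Hence Lemma
\ref{kzero} proves (c) $\Rightarrow$ (d).

\subsection{A moving lemma}

\begin{prop} \label{moving}
Let $E,E'$ be $\cA$-line bundles with trivial reduced norm, not
necessarily stable, such that $\nu(E)=\nu(E')$. Then for all large $N$
there are generators
$$ s \in H^0(C,E \otimes \omega^N) \qquad \text{and} \qquad
s' \in H^0(C,E' \otimes \omega^N) $$
such that $Z(s)=Z(s')$ and this divisor is reduced.
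\end{prop}

\begin{proof}
By assumption $E$ and $E'$ have generators with the same divisor.
Sending both generators to $1$, we view $E$ and $E'$ as subsheaves of
$A$. Their stalks are then $E_x = h_x\cA_x$ and $E'_x = h'_x\cA_x$,
with $v_x(\Nrd h_x) = v_x(\Nrd h'_x)$. Let $\Sigma$ be the finite set
of points where $E_x \neq E'_x$; we also regard it as a reduced
divisor. By Lemma \ref{local}(3), for $x \in \Sigma$ we have
\begin{equation} \label{commutators}
\hat E'_x = \prod_{i=1}^{t} [a_{i,x},b_{i,x}] \cdot \hat E_x,
\qquad a_{i,x}, b_{i,x} \in \hat A_x^*,
\end{equation}
where $[a,b]=aba^{-1}b^{-1}$. Inserting trivial factors, we take $t$
independent of $x$. The stabilizer of $\hat E_x$ in $\hat A_x^*$ is
open. So \eqref{commutators} remains true if the $a_{i,x}$ and
$b_{i,x}$ are replaced by sufficiently close elements.

\bigskip
\noindent
We first choose global approximations with simple zeros. Let
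$\cB = \cEnd_\cA(E)$. This is an Azumaya algebra contained in $A$,
with stalks $h_x\cA_xh_x^{-1}$, and it acts on $E$ by left
multiplication. We say that $c \in A^*$ is \emph{good} if for each
$x \notin \Sigma$ we can write
$$ c = \lambda_x c_x, \qquad \lambda_x \in K^*, \quad c_x \in \cB_x,
\quad v_x(\Nrd c_x) \in \{0,1\}. $$
The \emph{zeros} of $c$ are the finitely many points
$x \notin \Sigma$ where this valuation is $1$. At the other points
outside $\Sigma$ the element $c_x$ is a unit of $\cB_x$.

Any element of $\prod_{x \in \Sigma} \hat A_x^*$ can be approximated
by good elements whose zeros avoid a given finite set. Indeed, suppose
that its components lie in $\pi^{-n_0}\hat\cB_x$, and that we want to
match them modulo $\pi^{n_1}\hat\cB_x$, with $n_0,n_1 \geq 0$. Fix a
closed point $y \notin \Sigma$. For large $n$ the sheaf
$\cB(ny-n_1\Sigma)$ is globally generated and has no $H^1$. So the
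sections of $\cB(ny+n_0\Sigma)$ with the prescribed expansions form a
non-empty affine space under $H^0(C,\cB(ny-n_1\Sigma))$. Lemma
\ref{bertini}, applied to the algebra $\cB$, gives the required
element. At $y$ the factor $\lambda_y$ absorbs the pole.

Choosing them one after another, we obtain good elements $a_i,b_i$
which are close to the $a_{i,x},b_{i,x}$ and whose $2t$ sets of zeros
are pairwise disjoint. Let $Z_0$ be the reduced divisor formed by all
these zeros, and put
$$ u = \prod_{i=1}^{t} [a_i,b_i] \in A^*. $$
Then $\Nrd u = 1$, and $uE \cong E$.

\bigskip
\noindent
Next we compare $uE$ with $E'$. They agree at the points of $\Sigma$
by \eqref{commutators}. Let $x \notin \Sigma$, so that $E_x=E'_x$. The
central factors $\lambda_x$ cancel in each commutator. If
$x \notin Z_0$, it follows that $u \in \cB_x^*$, and $uE_x=E'_x$. If
$x \in Z_0$, then $x$ is a zero of exactly one element $c$ among the
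$a_i,b_i$, and
$$ u = \epsilon_1 c_x \epsilon_2 c_x^{-1} \epsilon_3
\qquad \text{with} \quad \epsilon_1,\epsilon_2,\epsilon_3 \in \cB_x^*. $$
Put $G_x = \epsilon_1 c_x E_x$. Then $G_x \subset E_x = E'_x$. Since
$c_x^{-1}E_x \supset E_x$, we also have
$$ uE_x = \epsilon_1 c_x \epsilon_2 c_x^{-1} E_x \ \supset \
\epsilon_1 c_x \epsilon_2 E_x = G_x. $$
The reduced norm of each of these two inclusions vanishes to order
$v_x(\Nrd c_x)=1$. For $x \notin Z_0$ put $G_x=E'_x=uE_x$. We have
constructed an $\cA$-line bundle $G$ with two injections
$$ G \lra uE \cong E \qquad \text{and} \qquad G \lra E', $$
both with divisor $Z_0$.

For large $N$ the bundle $G \otimes \omega^N$ is globally generated.
By Lemma \ref{bertini} it has a global section whose divisor is
reduced and disjoint from $Z_0$. We take for $s$ and $s'$ the two
images of this section.
\end{proof}

We can now prove (d) $\Rightarrow$ (a). Let $E,E' \in M(k)$ have the
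same invariant, and take $s,s'$ as in the proposition, with common
divisor $Z$. By \eqref{recover}, the points $\ell(s)$ and $\ell(s')$
of $Y_Z(k)$ lie in $Y_N^s$, and $\phi$ maps them to $E$ and $E'$.
Choosing a suitable affine chart in each factor of \eqref{fibre}, we
see that both points lie in an open subset of $Y_Z$ isomorphic to an
affine space. The restriction of $\phi$ to the line joining them
extends to a morphism $\PP^1 \to M$.

\subsection{Parametrizing the classes}

Let $E$ be an $\cA$-line bundle with trivial reduced norm, not
necessarily stable. For each $N$ fix $N'$ with
$H^1(C,\cA \otimes \omega^{N'-rN})=0$. Consider the open set of pairs
$$ (s,b) \in H^0(C,E \otimes \omega^N) \times
H^0(C,\cA \otimes \omega^{N'}) $$
such that $s$ is a generator, $Z(s)$ is reduced, and $b$ is invertible
along $Z(s)$. It maps to $Y_N$ by
$(s,b) \mapsto (Z(s), b \cdot \ell(s))$. Let $W_N(E)$ be the inverse
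image of $Y_N^s$, and let
$$ \psi_N : W_N(E) \lra M $$
be the composite with $\phi$. Thus $W_N(E)$ is an open subset of an
affine space over $k$, possibly empty.

\begin{lem} \label{param}
Let $F \supset k$ be a field and $E' \in M(F)$. If $E'$ lies in
$\psi_N(W_N(E)(F))$ for some $N$, then $\nu(E')=\nu(E_F)$. Conversely,
if $\nu(E')=\nu(E_F)$, then $E'$ lies in $\psi_N(W_N(E)(F))$ for all
large $N$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{onlyz} and \eqref{recover}.
For the second, apply Proposition \ref{moving} over $F$ to get $s,s'$
with common reduced divisor $Z$. The algebra $(\cA_F)_{|Z}$ is a
product of matrix algebras over fields, so its units act transitively
on $Y_Z(F)$. By the choice of $N'$, every section of
$\cA_F \otimes \omega^{N'}$ over $Z$ extends to $C_F$. Hence
$\ell(s') = b \cdot \ell(s)$ for a global section $b$ which is
invertible along $Z$, and $\psi_N(s,b)=E'$.
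\end{proof}

Given $\sigma \in S(\cA)$, choose $E$ with $\nu(E)=\sigma$ (Lemma
\ref{realize}). Let $F$ be an algebraic closure of $k(M)$. By Tsen's
theorem $S(\cA_F)$ is trivial. So Lemma \ref{param} shows that the
geometric generic point of $M$ is in the image of $\psi_N$ for large
$N$. Therefore $\psi_N$ is dominant. In particular $W_N(E)$ is
non-empty, and its $k$-points are dense. By the same lemma they map to
$\nu^{-1}(\sigma)$. This proves part (2) and the surjectivity of
$\nu$, and Theorem \ref{main} follows.

\subsection{Some remarks}

\noindent
{\bf (1)} If $k$ has cohomological dimension at most $1$, then
$M(k)/R$ has one element. Indeed $K$ then has cohomological dimension
at most $2$, so $\Nrd(A^*)=K^*$ by Suslin's theorem \cite{su}.

\bigskip
\noindent
{\bf (2)} Lemmas \ref{realize} and \ref{kzero} and Proposition
\ref{moving} hold for any Azumaya algebra. Together with
\eqref{fibre} and the homotopy invariance of $K_0(\cA)$, they show
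that $S(\cA)$ classifies the $\cA$-line bundles with trivial reduced
norm up to deformation over $\mathbb{A}^1$. For split $\cA$ there is
one class, in agreement with the theorem of Hogadi and Yadav
\cite{hy} that the stack of vector bundles with fixed determinant is
$\mathbb{A}^1$-connected.

\section{Applications}

\subsection{Retract rationality}

A $k$-variety is \emph{retract rational} if the identity of some dense
open subset factors through an open subset of an affine space. A
smooth projective variety $X$ is \emph{universally $\CH_0$-trivial} if
$\deg : \CH_0(X_F) \to \ZZ$ is bijective for all fields $F \supset k$.

\begin{thm} \label{retract}
The following conditions are equivalent.
\begin{enumerate}
\item $M$ is retract rational over $k$.
\item $M$ is universally $\CH_0$-trivial.
\item $S(\cA_F)$ is trivial for all fields $F \supset k$.
\item The generic point $\eta \in M(k(M))$ satisfies $\nu(\eta)=1$.
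\end{enumerate}
\end{thm}

\begin{proof}
The implication (1) $\Rightarrow$ (2) holds for every smooth
projective variety (\cite{cp1} Lemme 1.5). Theorem \ref{main}, applied
over $F$, gives (2) $\Rightarrow$ (3), and (3) $\Rightarrow$ (4) is
clear. Assume (4). By Lemma \ref{param}, applied with $E=\cA$ and
$F=k(M)$, the morphism $\psi_N : W_N(\cA) \to M$ has a section over a
dense open set $U \subset M$ for large $N$. The identity of $U$ then
factors through $\psi_N^{-1}(U)$, which is open in an affine space.
\end{proof}

These conditions can fail in each rank and genus.

\begin{prop}
Let $C_0$ be a complex curve of genus $g \geq 2$, and let $L$ be a
line bundle on $C_0$ of degree prime to $r$. Over $k=\CC(a,b)$ there
is a form $M_\cA$ of $\SU_{C_0}(r,L)$ with at least $r^{2g-2}$
classes for $R$-equivalence. It is unirational but not retract
rational over $k$.
\end{prop}

\begin{proof}
Put $C=(C_0)_k$. For $\xi \in JC_0[r] = H^1(C_0,\mu_r)$, let
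$f_\xi \in \CC(C_0)^*$ represent the corresponding Kummer class. Its
divisor is divisible by $r$. Given $\xi_1,\xi_2$, write
$f_i = f_{\xi_i}$. The two $\mu_r$-torsors on $C$ given by $af_1$ and
$bf_2$ define a cyclic Azumaya algebra $\cA$, with
$A=(af_1,bf_2)_r$.

The class of $\bar\cA$ in $H^2(\bar C,\mu_r)=\ZZ/r$ equals, up to
sign, both $\deg V_0$ and the Weil pairing of $\xi_1$ and $\xi_2$. So
we can choose $\xi_1,\xi_2$ such that $\deg V_0 \equiv \deg L$ modulo
$r$. As $\cEnd(V_0)$ is a direct sum of line bundles of degree zero,
$V_0$ is semistable, hence stable. Thus $M_\cA$ is a form of
$\SU_{C_0}(r,L)$.

The map $\xi \mapsto [f_\xi]$ is a homomorphism $JC_0[r] \to S(\cA)$.
Suppose that $cf_\xi \in \Nrd(A^*)$ with $c \in k^*$. Then the symbol
$(cf_\xi,af_1,bf_2)$ vanishes in $H^3(K,\ZZ/r)$. In $\CC((a))((b))$ we
have $c = a^ib^j$ modulo $r$-th powers. So over $\CC(C_0)((a))((b))$
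the symbol equals
$$ (f_\xi f_1^{-i} f_2^{-j}, \ af_1, \ bf_2). $$
Taking residues at $b$ and then at $a$, we find that
$f_\xi f_1^{-i} f_2^{-j}$ is an $r$-th power in $\CC(C_0)$. Hence the
kernel of our homomorphism is contained in
$\langle \xi_1,\xi_2 \rangle$, and $|S(\cA)| \geq r^{2g-2}$. We
conclude by Theorems \ref{main} and \ref{retract}.
\end{proof}

\subsection{Number fields}

In this subsection $k$ is a number field. For a place $v$ we put
$K_v = k_v(C)$, and we write $\cA_v$, $A_v$ for the base changes of
$\cA$, $A$. We use the following known results.

\begin{itemize}
\item[(i)] (\cite{ms} Theorem 12.2) Let $D$ be a central simple
algebra of squarefree degree $r$ over a field $F$ of characteristic
zero. Then $f \in F^*$ is a reduced norm from $D$ if and only if
$(f) \cup [D] = 0$ in $H^3(F,\mu_r^{\otimes 2})$.
\item[(ii)] (\cite{ka} Theorem 0.8) The map
$H^3(K,\mu_r^{\otimes 2}) \to \prod_v H^3(K_v,\mu_r^{\otimes 2})$ is
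injective.
\item[(iii)] (\cite{ka} Proposition 5.2) Let $v$ be a finite place,
prime to $r$, where $C$ has good reduction. A class in
$H^3(K_v,\mu_r^{\otimes 2})$ whose residues vanish at all closed
points of $C_{k_v}$ is zero.
\item[(iv)] (\cite{ko} Corollary 1.5) A smooth projective rationally
connected variety over $k_v$ has finitely many $R$-equivalence
classes, and they are open in the $v$-adic topology.
\end{itemize}

\begin{thm} \label{global}
Let $k$ be a number field and $M=M_\cA$.
\begin{enumerate}
\item $M(k)$ is dense in $\prod_v M(k_v)$.
\item If $r$ is squarefree, then $M(k)/R$ is finite, and the map
$$ M(k)/R \lra \prod_v M(k_v)/R $$
is bijective.
\end{enumerate}
\end{thm}

\begin{proof}
Let $T$ be a finite set of places which contains the archimedean ones
and those dividing $r$. We take $T$ so large that $C$ has a smooth
projective model over the ring of $T$-integers, to which $\cA$ extends
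as an Azumaya algebra.

(1) Since $M(k) \neq \emptyset$, it suffices to approximate given
points $E_v \in M(k_v)$, $v \in T$, for every such set $T$. By Lemma
\ref{bertini} and \eqref{recover}, for large $N$ we have
$E_v=\phi(y_v)$ with $y_v \in Y_N^s(k_v)$. The morphism $Y_N \to U_N$
is smooth, and $U_N$ is open in a projective space. So by the implicit
function theorem there is a divisor $Z \in U_N(k)$ such that
$Y_Z(k_v)$ contains a point $y'_v$ close to $y_v$, for each $v \in T$.

Let $x \in Z$ and let $w$ be a place of $\kappa(x)$. If $w$ lies over
$v \in T$, then $\cA \otimes \kappa(x)_w$ is split, because
$Y_Z(k_v) \neq \emptyset$. Otherwise $x$ extends to a point of the
model with values in the ring of integers of $\kappa(x)_w$. This ring
has trivial Brauer group, so $\cA \otimes \kappa(x)_w$ is split again.
By the Albert--Brauer--Hasse--Noether theorem $\cA \otimes \kappa(x)$
is split. Hence $Y_Z$ is of the form \eqref{fibre} and satisfies weak
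approximation. If $y \in Y_Z(k)$ is close to the $y'_v$, then
$y \in Y_N^s$ and $\phi(y)$ is close to the $E_v$.

(2) By Theorem \ref{main} the map in question is the homomorphism
$S(\cA) \to \prod_v S(\cA_v)$. Let $v \notin T$ and
$f \in (K_v)^*_{\cA_v}$. The residue of $(f) \cup [A_v]$ at a closed
point $x$ is $v_x(f) \cdot [\cA_v \otimes \kappa(x)]$. This is zero,
since $m_x$ divides $v_x(f)$. By (iii) and (i) we obtain
\begin{equation} \label{goodplace}
(K_v)^*_{\cA_v} = \Nrd(A_v^*) \qquad \text{for} \quad v \notin T.
\end{equation}
In particular $S(\cA_v)$ is trivial for $v \notin T$. By (iv) the
product is finite. By (iv) and part (1) our map is surjective.

Suppose that the class of $f \in K^*_\cA$ lies in the kernel. For
$v \in T$ choose $c_v \in k_v^*$ with $c_vf \in \Nrd(A_v^*)$. By weak
approximation in $k$ there is $c \in k^*$ such that $c/c_v$ is an
$r$-th power in $k_v$ for all $v \in T$. Then $cf \in \Nrd(A_v^*)$ for
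$v \in T$, and also for $v \notin T$ by \eqref{goodplace}. By (i) and
(ii) it follows that $cf \in \Nrd(A^*)$. So the class of $f$ is
trivial.
\end{proof}

\subsection{Intersections of two quadrics}

Let $X \subset \PP^5$ be a smooth complete intersection of two
quadrics over a field $k$ of characteristic zero. Let $C$ be the curve
of genus $2$ which parametrizes the connected families of planes in
the quadrics containing $X$. For $(c,x) \in C \times X$, the planes of
the family $c$ through $x$ form a smooth conic. We obtain a
Severi--Brauer scheme over $C \times X$ which is defined over $k$, and
hence an Azumaya algebra $\cB$ of degree $2$.

By the theorem of Newstead \cite{ne} and Narasimhan--Ramanan
\cite{nr1}, we have $\bar X \cong \SU_{\bar C}(2,L)$ with $\deg L$
odd, and this conic bundle is the projectivization of a Poincar\'e
bundle (see also \cite{ku} section 5, where the Poincar\'e bundle is
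described as the family of spinor bundles). So if
$X(k) \neq \emptyset$, Lemma \ref{recognition} shows that
$X \cong M_\cA$ with $r=2$. Theorems \ref{main}, \ref{retract} and
\ref{global} now give the following result, whose statements on
$X(k)/R$ are all that is needed for finiteness, the case
$X(k)=\emptyset$ being trivial.

\begin{cor} \label{quadrics}
Let $X \subset \PP^5$ be a smooth complete intersection of two
quadrics over a field $k$ of characteristic zero, with
$X(k) \neq \emptyset$.
\begin{enumerate}
\item The map $X(k)/R \to \CH_0(X)$ is injective.
\item $X$ is retract rational if and only if it is universally
$\CH_0$-trivial.
\item If $k$ is a number field, then $X(k)/R$ is finite, and the map
$X(k)/R \to \prod_v X(k_v)/R$ is bijective.
\end{enumerate}
\end{cor}

For comparison with (2), $X$ is rational over $k$ if and only if it
contains a line defined over $k$ (\cite{ht}, \cite{bw}).

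\begin{thebibliography}{CSk2}

\bibitem[BW]{bw} O. Benoist, O. Wittenberg: Intermediate Jacobians and
rationality over arbitrary fields, Ann. Sci. \'Ec. Norm. Sup\'er. 56
(2023).

\bibitem[CT]{ct} J.-L. Colliot-Th\'el\`ene: Vari\'et\'es presque
rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences,
in: Arithmetic Geometry, Lecture Notes in Math. 2009, Springer.

\bibitem[CC]{cc} J.-L. Colliot-Th\'el\`ene, D. Coray: L'\'equivalence
rationnelle sur les points ferm\'es des surfaces rationnelles
fibr\'ees en coniques, Compositio Math. 39 (1979).

\bibitem[CP1]{cp1} J.-L. Colliot-Th\'el\`ene, A. Pirutka:
Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable,
Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[CP2]{cp2} J.-L. Colliot-Th\'el\`ene, A. Pirutka: Certaines
fibrations en surfaces quadriques r\'eelles, preprint (2024).

\bibitem[CS]{cs} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc: La
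$R$-\'equivalence sur les tores, Ann. Sci. \'Ec. Norm. Sup\'er. 10
(1977).

\bibitem[CSS]{css} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc,
P. Swinnerton-Dyer: Intersections of two quadrics and Ch\^atelet
surfaces I, II, J. Reine Angew. Math. 373, 374 (1987).

\bibitem[CSk1]{csk1} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov:
Approximation faible pour les intersections de deux quadriques en
dimension 3, C. R. Acad. Sci. Paris 314 (1992).

\bibitem[CSk2]{csk2} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov:
Groupe de Chow des z\'ero-cycles sur les fibr\'es en quadriques,
$K$-Theory 7 (1993).

\bibitem[G]{gi} P. Gille: La $R$-\'equivalence sur les groupes
alg\'ebriques r\'eductifs d\'efinis sur un corps global, Publ. Math.
IH\'ES 86 (1997).

\bibitem[HT]{ht} B. Hassett, Yu. Tschinkel: Rationality of complete
intersections of two quadrics over nonclosed fields, Enseign. Math. 67
(2021).

\bibitem[HY]{hy} A. Hogadi, S. Yadav: $\mathbb{A}^1$-connectedness of
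moduli of vector bundles on a curve, J. Inst. Math. Jussieu 23 (2024).

\bibitem[IP]{ip} J. N. Iyer, R. Parimala: Period-index problem for
hyperelliptic curves, preprint (2022).

\bibitem[Ka]{ka} K. Kato: A Hasse principle for two dimensional global
fields, J. Reine Angew. Math. 366 (1986).

\bibitem[KS]{ks} A. King, A. Schofield: Rationality of moduli of
vector bundles on curves, Indag. Math. 10 (1999).

\bibitem[Ko]{ko} J. Koll\'ar: Rationally connected varieties over
local fields, Ann. of Math. 150 (1999).

\bibitem[Ku]{ku} A. Kuznetsov: Instanton bundles on Fano threefolds,
Cent. Eur. J. Math. 10 (2012).

\bibitem[L]{li} M. Lieblich: Twisted sheaves and the period-index
problem, Compositio Math. 144 (2008).

\bibitem[MS]{ms} A. S. Merkurjev, A. A. Suslin: $K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism, Izv. Akad.
Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[NR1]{nr1} M. S. Narasimhan, S. Ramanan: Moduli of vector
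bundles on a compact Riemann surface, Ann. of Math. 89 (1969).

\bibitem[NR2]{nr2} M. S. Narasimhan, S. Ramanan: Geometry of Hecke
cycles I, in: C. P. Ramanujam, a tribute, Springer (1978).

\bibitem[N]{ne} P. E. Newstead: Stable bundles of rank 2 and odd
degree over a curve of genus 2, Topology 7 (1968).

\bibitem[PS]{ps} R. Parimala, V. Suresh: Zero-cycles on quadric
fibrations: finiteness theorems and the cycle map, Invent. Math. 122
(1995).

\bibitem[Q]{qu} D. Quillen: Higher algebraic $K$-theory I, Lecture
Notes in Math. 341, Springer (1973).

\bibitem[Ra]{ra} S. Ramanan: The moduli spaces of vector bundles over
an algebraic curve, Math. Ann. 200 (1973).

\bibitem[Re]{re} I. Reiner: Maximal Orders, Academic Press (1975).

\bibitem[Sa]{sa} P. Salberger: Zero-cycles on rational surfaces over
number fields, Invent. Math. 91 (1988).

\bibitem[Su]{su} A. A. Suslin: Algebraic $K$-theory and the
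norm-residue homomorphism, J. Soviet Math. 30 (1985).

\end{thebibliography}

\end{document}
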